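\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\def\G{{\mathcal G}}
\def\C{{\mathcal C}}
\def\N{{\mathcal N}}
\def\SS{{\mathcal S}}
\def\ex{{\mathbb E}}
\def\pr{{\mathbb P}}
\def\eps{\epsilon}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\aut}{aut}
\DeclareMathOperator{\emb}{emb}

\title{Hamilton cycles and other large subgraphs\\ in random regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the limiting distribution of the number of copies of a bounded-degree graph $H$ in the random $d$-regular graph, where $n^{\eps}\le d\le(1-\eps)n$ and $H$ may have any number of vertices up to $n$. Under a density condition and a non-degeneracy condition, the count is normal when an explicit parameter tends to zero, and log-normal when this parameter tends to a positive constant. In particular, the number of Hamilton cycles is asymptotically normal in this whole range of $d$, and its fluctuation is determined by the number of triangles.
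\end{abstract}

\section{Introduction}

Let $Z_H$ be the number of copies of a graph $H$ in a random graph. In $\G(n,p)$ the law of $Z_H$ depends strongly on the size of $H$. For fixed $H$, Ruci\'nski~\cite{Ruc} characterised when $Z_H$ is asymptotically normal. For spanning $H$, log-normal laws appear. They were found by Janson~\cite{J94} for perfect matchings and Hamilton cycles, and by Gao~\cite{Gspan} for triangle factors. Between these extremes, Gao and Sato~\cite{GS} located a transition from the normal to the log-normal law for matchings of a given size.

Let $\G(n,d)$ be a uniformly random $d$-regular graph on $[n]$. For fixed $d$, short cycle counts are asymptotically Poisson~\cite{Bol,Wor}. For growing $d$, normality of various small subgraph counts was proved in~\cite{MWW,GW}, then by Gao~\cite{Gtri} for triangles when $d=O(\sqrt n)$, and by Sah and Sawhney~\cite{SS} for all fixed connected graphs other than stars when $\min(d,n-d)\ge n/\log n$. Large subgraphs are much less understood. For fixed $d$, Janson~\cite{J95} found the limit laws for Hamilton cycles and perfect matchings, building on Robinson and Wormald~\cite{RW}. For growing $d$, the only limit law we know of for the number of copies of a spanning graph is Gao's theorem on perfect matchings~\cite{Gpm}, which holds for $d$ up to about $n^{1/7}$. Gao~\cite{Gtri} drew attention to the absence of results for large $H$ and growing $d$. She also suggested that the transition seen for matchings in $\G(n,p)$ may be a general phenomenon. Sah and Sawhney~\cite{SS} asked for the distribution of spanning subgraph counts in the dense case.

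We prove one theorem for bounded-degree graphs $H$ of every size and for all $n^\eps\le d\le(1-\eps)n$. It expresses $\log Z_H$, up to a negligible error, as an explicit linear combination of finitely many small subgraph statistics. It shows that the number of cycles of any length $3\le\ell\le n$ is asymptotically normal. For Hamilton cycles it gives
\[
\frac{Z_{C_n}}{\ex Z_{C_n}}=1-\frac{2\,(Z_{C_3}-\ex Z_{C_3})}{d^3}+o_p(d^{-3/2}).
\]
It also locates a transition from the normal to the log-normal law, for instance at $d=\Theta(n^{2/3})$ for triangle factors and for squares of Hamilton cycles.

The main obstacle is cancellation. Two Hamilton cycles of $\G(n,d)$ typically share about $2n/d$ edges, and this overlap contributes a factor $e^{\Theta(n/d)}$ to the second moment. Regularity cancels this factor so accurately that the relative variance is of order $d^{-3}$. We avoid computing the cancellation. We introduce a polynomial $f(t)$ with $f(1)$ proportional to $Z_H$, and show that a close approximation of $\ex f(t)f(s)$ has no zeros in a complex polydisc of radius $n^{\eps/5}$. Rough estimates suffice for this. The second moment is then determined by boundedly many Taylor coefficients at the origin. These are statistics of small subgraphs, and for them the cancellation follows from the fact that every vertex has degree $d$.

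Several ingredients are borrowed. Passing from a zero-free region to a short Taylor series is Barvinok's interpolation method~\cite{Bar}, and the zero-free region comes from a polymer expansion~\cite{KP}. Counting overlaps of two copies of a spanning graph follows Riordan~\cite{Rio}. Our treatment of small subgraph statistics follows that of Janson's graph factors in~\cite{SS}. The last step is a form of small subgraph conditioning~\cite{RW,J95}. The only substantial result used without proof is an enumeration theorem of Isaev and McKay~\cite{IM}.

We do not treat $d=n^{o(1)}$ or $n-d=o(n)$, nor the range beyond the transition in which the variance of $\log Z_H$ diverges.

\section{Main results}

\subsection{Distribution of $Z_H$}

Throughout, $\Delta$ and $0<\eps\le1/2$ are fixed, $n\to\infty$, $dn$ is even, and
\[
n^\eps\le d\le(1-\eps)n,\qquad p=\frac d{n-1},\qquad G=\G(n,d).
\]
The graph $H=H(n)$ has at least one edge, at most $n$ vertices, and maximum degree at most $\Delta$. Let $\mu_H=\ex Z_H$. We write $o_p(x)$ for a random variable whose ratio to $x$ tends to $0$ in probability.

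For a graph or multigraph $F$, let $v(F)$, $|F|$ and $c(F)$ be its numbers of vertices, edges and components. Let $\emb(F,H)$ be the number of embeddings of $F$ in $H$, and let $N(F)=\emb(F,H)/\aut(F)$ be the number of copies. The path with $k$ edges is $P_k$, and $(x)_k=x(x-1)\cdots(x-k+1)$. Our density condition is
\begin{equation}\label{dens}
\emb(F,H)\le n^{v(F)}(n^{-\eps}p)^{|F|}\quad\text{for every connected $F\subseteq H$ with $|F|\ge1$.}
\end{equation}

Put $W_{uv}=1_{\{uv\in G\}}/p-1$. For a loopless multigraph $\Gamma$ define the \emph{graph factor}
\[
I(\Gamma)=\sum_{\varphi:V(\Gamma)\to[n]\text{ injective}}\ \prod_{xy\in\Gamma}W_{\varphi(x)\varphi(y)} .
\]
Let $\C$ be the finite set of unlabelled connected graphs with minimum degree at least two and at most $10/\eps$ edges. Set $a_F=N(F)/(n)_{v(F)}$ for $F\in\C\setminus\{C_3\}$, and
\[
a_{C_3}=\frac{N(C_3)}{(n)_3}-\frac{N(P_3)}{(n)_4}+\frac{2N(P_2\cup P_1)}{(n)_5}-\frac{8N(3P_1)}{(n)_6},
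\]
where the unions are vertex-disjoint. Finally, let
\[
\nu_F^2=\aut(F)\,n^{v(F)}\Big(\frac{1-p}{p}\Big)^{|F|},\qquad
X=\sum_{F\in\C}a_F\big(I(F)-\ex I(F)\big),\qquad
\sigma^2=\sum_{F\in\C}a_F^2\nu_F^2 .
\]

\begin{thm}\label{main}
Suppose that \eqref{dens} holds, that $\sigma=O(1)$, and that $\sigma\gg|H|/(nd^2)$. Then
\[
\var Z_H\sim(e^{\sigma^2}-1)\mu_H^2,\qquad
\log\frac{Z_H}{\mu_H}=X-\frac{\sigma^2}2+o_p(\sigma),\qquad
\frac X\sigma\xrightarrow{d}\N(0,1).
\]
In particular:
\begin{enumerate}
\item[(a)] if $\sigma\to0$, then $(Z_H-\mu_H)/\sqrt{\var Z_H}\xrightarrow{d}\N(0,1)$;
\item[(b)] if $\sigma\to\sigma_0>0$, then $\log(Z_H/\mu_H)\xrightarrow{d}\N(-\sigma_0^2/2,\sigma_0^2)$.
\end{enumerate}
\end{thm}

\begin{remark}\label{rem:dens}
If $H\subseteq G$ then $\emb(F,H)\le\emb(F,G)$, and for fixed $F$ the right side has mean asymptotic to $n^{v(F)}p^{|F|}$. So \eqref{dens} is the natural first moment condition, strengthened by a factor $n^{\eps}$ in $p$. Since $\emb(F,H)\le n\Delta^{|F|}$ for connected $F$, it holds whenever $p\ge n^{-1/m(H)+2\eps}$, where $m(H)=\max_{F\subseteq H}|F|/(v(F)-1)$. Some lower bound on $\sigma$ is needed, because $Z_H$ is constant when $H$ is a star.
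\end{remark}

The triangle term has a simple form. Let $\theta=n^3a_{C_3}$. Let $h_u$ be the degree of $u$ in $H$, and let $m_j=n^{-1}\sum_uh_u^j$. We have $N(P_3)=\sum_{uv\in H}(h_u-1)(h_v-1)-3N(C_3)$, $N(P_2\cup P_1)=N(P_2)(|H|-O(1))$ and $N(3P_1)=|H|^3/6+O(|H|^2)$. Hence
\begin{equation}\label{theta}
\theta=N(C_3)-\frac1n\sum_{uv\in H}(h_u-1)(h_v-1)+\frac{m_1(m_2-m_1)}2-\frac{m_1^3}6+O\Big(\frac{N(C_3)}n+\frac{|H|}{n^2}\Big).
\end{equation}
By regularity, $I(C_3)-6Z_{C_3}/p^3$ is constant. Thus the triangle contributes $(6+o(1))\theta(Z_{C_3}-\mu_{C_3})/d^3$ to $X$, and $(6+o(1))\theta^2(1-p)^3/d^3$ to $\sigma^2$. It contributes even if $H$ is triangle-free.

\subsection{Cycles, trees and factors}

\begin{cor}\label{cor:cycles}
For every $\ell=\ell(n)$ with $3\le\ell\le n$, the number of $\ell$-cycles in $G$ is asymptotically normal. For Hamilton cycles,
\[
\frac{\var Z_{C_n}}{\mu_{C_n}^2}\sim\frac{2(1-p)^3}{3d^3},\qquad
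\frac{Z_{C_n}}{\mu_{C_n}}=1-\frac{2(Z_{C_3}-\mu_{C_3})}{d^3}+o_p(d^{-3/2}).
\]
\end{cor}

\begin{cor}\label{cor:trees}
In each of the following cases $Z_H$ is asymptotically normal, and $\var Z_H/\mu_H^2\sim6\theta^2(1-p)^3/d^3$.
\begin{enumerate}
\item[(a)] $H$ is a spanning tree and $|\theta|\gg d^{-1/2}$. Here $\theta=-\frac13-\frac1n\sum_{uv\in H}(h_u-2)(h_v-2)+O(\frac1n)$.
\item[(b)] $H$ is spanning and $r$-regular for a fixed $r\ge2$, its girth tends to infinity, and $p\ge n^{-2/r+\eps}$. Here $\theta\to-(1+(r-1)^3)/6$.
\end{enumerate}
\end{cor}

\begin{cor}\label{cor:trans}
The conclusions of Theorem~\ref{main} hold in the following cases.
\begin{enumerate}
\item[(a)] $H$ consists of $k=O(d^{3/2})$ disjoint triangles. Here $\sigma^2\sim6k^2(1-p)^3/d^3$.
\item[(b)] $H$ is a $C_\ell$-factor for a fixed $\ell\ge4$, and $d=\Omega(n^{2/\ell})$. Here
$\sigma^2\sim\frac{2n^2(1-p)^\ell}{\ell d^\ell}+\frac{2(1-p)^3}{3d^3}$.
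\item[(c)] $H$ is the square of a Hamilton cycle, and $d=\Omega(n^{2/3})$. Here $\sigma^2\sim6n^2(1-p)^3/d^3$.
\end{enumerate}
\end{cor}

For example, the number of triangle factors is asymptotically normal for $d\gg n^{2/3}$. For $d\sim cn^{2/3}$ it is log-normal, with $\sigma_0^2=2/(3c^3)$.

\begin{proof}[Proof of Corollaries~\ref{cor:cycles}--\ref{cor:trans}]
Apply Theorem~\ref{main} with a sufficiently small constant in place of $\eps$. The bound $\emb(F,H)\le n\Delta^{|F|}$ gives \eqref{dens} when $F$ is a tree. It also gives \eqref{dens} in Corollary~\ref{cor:trees}(b), where every other connected $F$ has $|F|\le rv(F)/2$ and $|F|\to\infty$. When $H$ is a union of disjoint $\ell$-cycles, it remains to compare $2\ell N(C_\ell)$ with $d^\ell$, which is immediate in each case. In the square of $C_n$, any $v$ vertices with $2\le v<n/2$ span at most $2v-3$ edges. So $m(H)=2+o(1)$ and Remark~\ref{rem:dens} applies. Moreover, each $F\in\C\setminus\{C_3\}$ contributes $O(n^2d^{-3}(np^2)^{3-v(F)})=o(n^2/d^3)$ to $\sigma^2$.

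The values of $\sigma$ now follow from \eqref{theta}. For $H=C_\ell$ with $\ell\ge4$ and $x=\ell/n$, it gives $\theta=-x(1-2x+4x^2/3)+O(x/n)$. So $|\theta|=\Theta(x)$, and $\theta\to-1/3$ when $\ell=n$. In every case $|\theta|\gg d^{-1/2}|H|/n$, and hence $\sigma\gg|H|/(nd^2)$.
\end{proof}

\subsection{Subgraph probabilities}

We identify a set of pairs with the graph it spans. Define $\phi_S$ by M\"obius inversion from
\[
\log\frac{\pr(F\subseteq G)}{p^{|F|}}=\sum_{\emptyset\ne S\subseteq F}\phi_S,
\]
and put $\psi_S=e^{\phi_S}-1$. The following estimate is what we need about the law of $G$.

\begin{thm}\label{prob}
Fix $D$ and $K$. If $1\le|S|\le K$, then $\phi_S$ and $\psi_S$ are $O(d^{-|S|/2}n^{1-c(S)})$. Uniformly over graphs $F$ on $[n]$ with maximum degree at most $D$,
\[
\log\frac{\pr(F\subseteq G)}{p^{|F|}}=\sum_{S\subseteq F,\ 1\le|S|\le K}\phi_S+O(nd^{-K/2}).
\]
\end{thm}

Theorem~\ref{prob} is proved in Section~\ref{sec:prob}. Section~\ref{sec:factors} treats graph factors. In Section~\ref{sec:taylor} we define $f(t)$ and estimate the Taylor coefficients of its logarithm. The zero-free region is established in Section~\ref{sec:zero}, and Theorem~\ref{main} is proved in Section~\ref{sec:final}. Implicit constants may depend on all fixed parameters. We assume \eqref{dens} from Section~\ref{sec:factors} on.

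\section{Proof of Theorem~\ref{prob}}\label{sec:prob}

For a pair $e=uv$, let $b_e\in\mathbb R^n$ be the indicator vector of $\{u,v\}$. Let $Q_F=\sum_{e\notin F}b_eb_e^{T}$. Write $\log(1+p(e^{iz}-1))=\sum_\ell\lambda_\ell z^\ell$, so that $\lambda_\ell=O(p)$ and $i^{-\ell}\lambda_\ell$ is real.

\begin{thm}[Isaev and McKay~\cite{IM}]\label{IM}
Fix $D$ and $B$. There are constants $\ell_0,r_0$ such that, uniformly over $F$ with maximum degree at most $D$, the number of $d$-regular graphs on $[n]$ containing $F$ is
\[
\frac{2\,p^{|F|-dn/2}(1-p)^{-(n-1-d)n/2}}{\det(2\pi p(1-p)Q_F)^{1/2}}
\exp\Big(\sum_{r=1}^{r_0}\frac{\kappa_r(R_F)}{r!}+O(n^{-B})\Big).
\]
Here $\kappa_r$ is the $r$th cumulant, $Y$ is a centred Gaussian vector with covariance $(p(1-p)Q_F)^{-1}$, $Y_e=b_e^TY$, and
\[
R_F=i(1-p)\sum_{e\in F}Y_e+\sum_{\ell=3}^{\ell_0}\lambda_\ell\sum_{e\notin F}Y_e^\ell .
\]
\end{thm}

This is the main theorem of~\cite{IM} for the host graph $K_n-F$ and the degrees $d-\deg_F(j)$, with all their parameters $\lambda_{jk}$ equal to $p$. Their assumptions hold because the Cheeger constant and the least signless Laplacian eigenvalue of the host are $\Omega(n)$, because $p(1-p)=\Omega(n^{\eps-1})$, and because the degree discrepancies $\delta_j=(1-p)\deg_F(j)$ are bounded.

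Since $Q_\emptyset$ is $(n-2)$ times the identity plus the all-ones matrix,
\[
g(e,e'):=b_e^TQ_\emptyset^{-1}b_{e'}=\frac{|e\cap e'|-2/(n-1)}{n-2}=O\Big(\frac{\omega(e,e')}{n}\Big),
\]
where $\omega(e,e')$ is $1$ if $e$ meets $e'$ and $1/n$ otherwise. In particular $\sum_{e'\in F}|g(e,e')|=O(1/n)$ for every pair $e$. As $Q_F=Q_\emptyset-\sum_{e\in F}b_eb_e^T$, we obtain
\begin{align*}
b_e^TQ_F^{-1}b_{e'}&=\sum_{j\ge0}\ \sum_{e_1,\dots,e_j\in F}g(e,e_1)g(e_1,e_2)\cdots g(e_j,e'),\\
-\log\det(Q_\emptyset^{-1}Q_F)&=\sum_{j\ge1}\frac1j\sum_{e_1,\dots,e_j\in F}g(e_1,e_2)\cdots g(e_j,e_1).
\end{align*}
In both series the $j$th term is at most $n\cdot O(1/n)^j$.

Write $\sum_{e\notin F}=\sum_e-\sum_{e\in F}$ in $R_F$. By Wick's formula, each cumulant is a sum over connected pairings of products of covariances, with polynomially many terms. Substitute the two series, truncated at a large constant order. Up to an error $O(n^{-B})$, this writes $\log(\pr(F\subseteq G)/p^{|F|})$ as a sum of boundedly many real terms. Each term is a sum over assignments of pairs to the nodes of a connected multigraph, with the following weights.
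\begin{itemize}
\item An \emph{inner} node ranges over $F$, has degree at least $1$, and has weight $O(1)$.
\item An \emph{outer} node ranges over all pairs, has degree at least $3$, and has weight $O(p)$.
\item A link between nodes with values $e,e'$ has weight $g(e,e')/(p(1-p))=O(\omega(e,e')/d)$.
\end{itemize}
Terms without inner nodes cancel against the count for $F=\emptyset$. Let $\phi'_S$ collect the assignments in which the set of values of the inner nodes is exactly $S$. It does not depend on $F$, it vanishes when $|S|$ exceeds a constant, and
\begin{equation}\label{phiprime}
\log\frac{\pr(F\subseteq G)}{p^{|F|}}=\sum_{\emptyset\neq S\subseteq F}\phi'_S+O(n^{-B}).
\end{equation}

To bound $\phi'_S$, take a term with $a\ge|S|$ inner nodes and $b$ outer nodes. It has at least $(a+3b)/2$ links. Suppose that $S$ and the $b$ outer pairs form a graph with $c'$ components and with $w$ vertices outside $V(S)$. Adding a pair to a graph increases the number of vertices minus the number of components by at most one. So $w-c'\le b-c(S)$. By connectedness, the product of the factors $\omega$ is at most $n^{1-c'}$. There are $O(n^w)$ such assignments, so they contribute
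\[
O\big(p^bd^{-(a+3b)/2}n^{w+1-c'}\big)=O\big(d^{-(a+b)/2}n^{1-c(S)}\big).
\]
Hence $\phi'_S=O(d^{-|S|/2}n^{1-c(S)})$.

We may assume $D\ge K$, and we take $B=3K$. M\"obius inversion of \eqref{phiprime} gives $\phi_S=\phi'_S+O(n^{-B})$ for $|S|\le K$, which proves the first assertion. The graph $F$ has $O(n^c)$ subgraphs with a given bounded number of edges and $c$ components. So the terms of \eqref{phiprime} with $|S|>K$ sum to $O(nd^{-K/2})$. Replacing $\phi'_S$ by $\phi_S$ in the other terms costs $O(n^{K-B})$. \qed

\section{Moments of graph factors}\label{sec:factors}

All multigraphs in this section have bounded size. We write $\|\cdot\|_q$ for the $L^q$ norm, where $q$ is any fixed even integer. Since $G$ is regular and $W_e$ takes only two values,
\begin{equation}\label{ident}
\sum_{v\ne u}W_{uv}=0,\qquad W_e^k=\alpha_kW_e+\beta_k,
\end{equation}
where $\alpha_k,\beta_k=O(p^{1-k})$ and $\beta_2=(1-p)/p$. For a multigraph $U$ on a subset of $[n]$ with edge multiplicities $k_e\ge1$, put
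\[
W_U=\prod_eW_e^{k_e},\qquad w(U)=\prod_{e:\,k_e=1}d^{-1/2}\prod_{e:\,k_e\ge2}p^{1-k_e}.
\]

\begin{lemma}\label{edge}
We have $\ex W_U=O(w(U))$. If $U$ and $U'$ are vertex-disjoint, then
\[
\ex W_UW_{U'}=\ex W_U\,\ex W_{U'}+O(w(U)w(U')/n).
\]
If every multiplicity in $U$ is two, then $\ex W_U\sim\prod_e\beta_2$.
\end{lemma}

\begin{proof}
If $U$ is simple, then
\[
\ex W_U=\sum_{F\subseteq U}(-1)^{|U|-|F|}\prod_{\emptyset\ne S\subseteq F}(1+\psi_S)=\sum_{\SS}\prod_{S\in\SS}\psi_S,
\]
where $\SS$ runs over the families of nonempty sets with union $U$. By Theorem~\ref{prob}, each product is $O(d^{-|U|/2})$. A set $S$ meeting two vertex-disjoint parts is disconnected and gives a further factor $1/n$. This proves the first two statements for simple graphs. Expanding multiple edges by \eqref{ident} gives all three statements in general.
\end{proof}

A product $I(\Gamma_1)\cdots I(\Gamma_r)$ is the sum of $I(U)$ over the boundedly many ways of \emph{gluing} $\Gamma_1,\dots,\Gamma_r$ into a multigraph $U$. In a gluing, vertices of different $\Gamma_i$ may be identified, but two vertices of the same $\Gamma_i$ may not. By symmetry, $\ex I(U)=(n)_{v(U)}\ex W_U$.

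The next lemma contains the cancellation caused by regularity.

\begin{lemma}\label{reduce}
For every fixed loopless multigraph $\Gamma$, the variable $\hat I(\Gamma)=n^{1-c(\Gamma)-|\Gamma|}d^{|\Gamma|/2}I(\Gamma)$ satisfies $\|\hat I(\Gamma)-\ex\hat I(\Gamma)\|_q=O(1)$.
\end{lemma}

\begin{proof}
We use induction on $v(\Gamma)+|\Gamma|$, counting isolated vertices as components. If $\Gamma$ has no vertices, then $\hat I(\Gamma)$ is constant. In each of the following cases, $\hat I(\Gamma)$ is a combination of smaller instances with bounded coefficients.
\begin{itemize}
\item $\Gamma$ has an isolated vertex. Deleting it divides $I$ by $n-v(\Gamma)+1$ and lowers $c$ by one.
\item $\Gamma$ has an edge of multiplicity $k\ge2$. By \eqref{ident}, $I(\Gamma)=\alpha_kI(\Gamma')+\beta_kI(\Gamma'')$, where this edge is single in $\Gamma'$ and absent from $\Gamma''$. As $c(\Gamma'')\le c(\Gamma)+1$, the coefficients of $\hat I(\Gamma')$ and $\hat I(\Gamma'')$ are $O(d^{(1-k)/2})$ and $O(d^{1-k/2})$.
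\item $\Gamma$ has a leaf $x$ with neighbour $u$. Summing over the image of $x$ and using \eqref{ident} gives
\begin{equation}\label{leaf}
I(\Gamma)=-\sum_{y\in V(\Gamma)\setminus\{u,x\}}I(\Gamma-x+uy).
\end{equation}
Each multigraph on the right has $|\Gamma|$ edges and at most $c(\Gamma)$ components.
\end{itemize}
Otherwise $\Gamma$ is simple with minimum degree at least two. Then any gluing $U$ of $q$ copies of $\Gamma$ has at least $v(U)$ distinct edges. An edge of multiplicity $k$ contributes $O(n^{k-1}d^{-k/2})$ to $w(U)$. So $n^{v(U)}w(U)=O((nd^{-1/2})^{q|\Gamma|})$, and $\|\hat I(\Gamma)\|_q=O(1)$.
\end{proof}

Call a graph \emph{admissible} if it is connected, contains a cycle, and either is $C_3$ or embeds in $H$. By \eqref{dens} and $d\ge n^\eps$, every subgraph $J$ of an admissible graph with $v(J)\ge1$ satisfies
\begin{equation}\label{sub}
n^{v(J)}p^{|J|}\ge n^{\eps}.
\end{equation}

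\begin{lemma}\label{glue}
Let $U$ be a gluing of admissible graphs $F_1,\dots,F_r$. Then
\[
\Theta(U):=n^{v(U)}w(U)\Big/\prod_i\big(n^{v(F_i)}p^{-|F_i|}\big)^{1/2}=O(1).
\]
If all $F_i$ have minimum degree at least two, then $\Theta(U)=o(1)$ unless every component of $U$ consists of a single $F_i$ or of two coinciding $F_i$.
\end{lemma}

\begin{proof}
Call a vertex or edge of $U$ \emph{private} if it lies in exactly one $F_i$. Let $v_1$ and $e_1$ be the numbers of private vertices and private edges. Let $J_i$ consist of the vertices and edges of $F_i$ that lie in at least two of $F_1,\dots,F_{i-1}$. If the vertex $x$ lies in $r_x$ of the graphs, then
\[
\Theta(U)=\prod_xn^{1-r_x/2}\prod_{k_e=1}\Big(\frac pd\Big)^{1/2}\prod_{k_e\ge2}p^{1-k_e/2}
\sim n^{(v_1-e_1)/2}\prod_i\big(n^{v(J_i)}p^{|J_i|}\big)^{-1/2}.
\]
Every edge at a private vertex is private. If all vertices of $F_i$ are private, then $F_i$ has at least as many private edges as private vertices, because it contains a cycle. Otherwise the same holds, as we can root a spanning tree of $F_i$ at a non-private vertex and map each private vertex to its parent edge. So $v_1\le e_1$, and \eqref{sub} gives the first assertion.

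Now let all minimum degrees be at least two. We have $\Theta(U)=o(1)$ unless all $r_x\le2$ and $v_1=e_1$. Counting incidences shows that if $v_1=e_1$, then both ends of every private edge are private. By connectedness, an $F_i$ with a private vertex is then a whole component of $U$. Any other $F_i$ shares all of its edges. As $r_x\le2$ and the graphs are connected, it shares them with one $F_j$, which coincides with it.
\end{proof}

\begin{lemma}\label{clt}
For admissible $F\in\C$, let $\xi_F=(I(F)-\ex I(F))/\nu_F$. The joint moments of the $\xi_F$ converge to those of independent standard normal variables.
\end{lemma}

\begin{proof}
Expand $\ex\prod_iI(F_i)/\nu_{F_i}$ over gluings. By Lemma~\ref{glue}, we may keep only the gluings given by partial matchings of the indices in which matched graphs coincide. Two copies of $F$ can coincide in $\aut(F)$ ways. By Lemma~\ref{edge}, the expectation factorises over components up to $o(1)$. A matched pair contributes $1+o(1)$, and an unmatched index contributes $\ex I(F_i)/\nu_{F_i}=O(1)$. Up to $o(1)$, these are the moments of independent normal variables with these bounded means and variance one. Centring gives the result.
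\end{proof}

\section{Taylor coefficients of the subgraph count}\label{sec:taylor}

Regard $H$ as a graph on $[n]$, and let $\pi$ be a uniformly random permutation of $[n]$. Define
\begin{equation}\label{f}
f(t)=f_H(t)=\ex_\pi\prod_{e\in H}(1+tW_{\pi e})=\sum_{F\subseteq E(H)}t^{|F|}\frac{I(F)}{(n)_{v(F)}} .
\end{equation}
Then $f(1)$ is a constant multiple of $Z_H$, and so $L:=Z_H/\mu_H=f(1)/\ex f(1)$. Write $\log f(t)=\sum_{k\ge1}\Lambda_kt^k$ as a formal power series. Let $X_k$ be the part of $X$ coming from graphs with $k$ edges.

By passing to subsequences, we assume from now on that $\sigma$ converges and that the set of admissible graphs in $\C$ does not depend on $n$. Note that the hypotheses of Theorem~\ref{main} imply $\sigma\gg n^{-3}$.

\begin{lemma}\label{coef}
Under the hypotheses of Theorem~\ref{main}, $\|\Lambda_k-\ex\Lambda_k-X_k\|_q=o(\sigma)$ for all fixed $k$ and $q$.
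\end{lemma}

\begin{proof}
By \eqref{ident} and \eqref{leaf}, $I(P_1)=0$, and $I(P_2)$, $I(2P_1)$ and $I(K_{1,3})$ are constant. Also, up to additive constants,
\[
I(P_3)=-I(C_3),\qquad I(P_2\cup P_1)=2I(C_3),\qquad I(3P_1)=-8I(C_3).
\]
So $\Lambda_1=0$, $\Lambda_2$ is constant, and $\Lambda_3-\ex\Lambda_3=X_3$. From now on let $k\ge4$.

A \emph{piece} is a connected subgraph $F$ of $H$ with $|F|\ge1$, together with an injection $\varphi:V(F)\to[n]$. Its weight is $t^{|F|}n^{-v(F)}W_{\varphi(F)}$. Two pieces \emph{conflict} if they share a vertex in $H$ or if their images share a vertex. By \eqref{f}, $f(t)$ is the sum, over conflict-free sets of pieces, of the product of the weights times $n^m/(n)_m$. Here $m$ is the total number of vertices of the pieces.

\begin{claim}\label{cluster}
$\Lambda_kt^k$ is the sum, over ordered tuples of pieces with $k$ edges in total, of the product of their weights times a coefficient $u$. The coefficient depends only on $n$, the numbers of vertices of the pieces, and the conflict graph. If the conflict graph has $b$ components, then $u=O(n^{1-b})$. For a single piece with $v$ vertices, $u=n^v/(n)_v$.
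\end{claim}

We prove the claim after the lemma. The \emph{type} of a tuple of $r$ pieces records the isomorphism classes $F_1,\dots,F_r$, the way they overlap in $H$, and the gluing $\Gamma$ formed by their images. There are boundedly many types. A type contributes to $\Lambda_k$ a term
\[
Y=uM\,n^{-\sum_iv(F_i)}I(\Gamma),
\]
where $M$ is, up to a bounded symmetry factor, the number of ways to place the pieces in $H$ with the given overlaps. Put $\rho=|H|/n$.

\smallskip\noindent\emph{Case (a): every $F_i$ is a tree.}
Suppose that the union of the pieces in $H$ has $a$ components. Then $M=O(\rho n^a)$. Form a bipartite multigraph whose vertices are these $a$ components and the components of $\Gamma$, with one edge for each piece. It has $b$ components, so $a+c(\Gamma)-b\le r$. Since $\sum_iv(F_i)=k+r$, the coefficient of $I(\Gamma)$ in $Y$ is $O(\rho n^{1-c(\Gamma)-k})$. Lemma~\ref{reduce} gives
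\[
\|Y-\ex Y\|_q=O(\rho d^{-k/2})=O(\rho d^{-2})=o(\sigma).
\]

\smallskip\noindent\emph{Case (b): some $F_i$ contains a cycle.}
Call such pieces \emph{cyclic}, and put $s(F)=N(F)(n^{v(F)}p^{|F|})^{-1/2}$. We first show that
\begin{equation}\label{Ybound}
\|Y\|_q=O\Big(\prod_{F_i\text{ cyclic}}s(F_i)\prod_{F_i\text{ a tree}}d^{-|F_i|/2}\Big).
\end{equation}
Order the pieces with the cyclic ones first, in such a way that at most $b-1$ of the trees conflict with no earlier piece. A tree meeting an earlier piece in $H$ has $O(1)$ placements, and any other tree has $O(n)$ placements. Hence
\[
uM=O\Big(n^{j}\prod_{F_i\text{ cyclic}}N(F_i)\Big),
\]
where $j$ is the number of trees whose image meets the image of an earlier piece.

Expand $\ex I(\Gamma)^q$ over gluings $U$. Build $U$ by inserting first the cyclic pieces of all $q$ copies, and then the trees in order. Lemma~\ref{glue} bounds $n^{v(U)}w(U)$ after the first stage. Inserting a tree $T$ that meets the current multigraph in a forest $J$ multiplies $n^{v(U)}w(U)$ by at most
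\[
n^{v(T)-v(J)}d^{-|T|/2}(d/p)^{|J|}\le n^{v(T)}d^{-|T|/2}n^{|J|-v(J)} .
\]
The last factor is at most $1$, and it is at most $1/n$ when $J$ has a vertex. The latter happens at least $qj$ times, which proves \eqref{Ybound}.

Let $s_*=\sigma+\rho d^{-3/2}$. Then $s_*=O(1)$ and $s_*d^{-1/2}=o(\sigma)$. Every fixed connected $F$ of minimum degree at least two has $s(F)=O(s_*)$. For $F\in\C\setminus\{C_3\}$ this follows from the definition of $\sigma$. For $C_3$ it follows from \eqref{theta}, which gives $N(C_3)\le2|\theta|+O(\rho)$. For $F\notin\C$, condition \eqref{dens} gives
\begin{equation}\label{big}
s(F)^2\le N(F)n^{-\eps|F|}=O(n^{-9})=o(\sigma^2).
\end{equation}
If a cyclic $F$ has a leaf, we compare it with its $2$-core. Each pendant edge multiplies $n^{v(F)}p^{|F|}$ by $np\ge d$ and multiplies $N(F)$ by $O(1)$. So $s(F)=O(s_*d^{-1/2})$.

By \eqref{Ybound}, we therefore have $\|Y\|_q=o(\sigma)$ unless every piece has minimum degree at least two. Among the remaining types, those with $r=1$ sum to $\sum_FN(F)I(F)/(n)_{v(F)}$. After centring, this equals $X_k$ if $k\le10/\eps$. Otherwise it has norm $o(\sigma)$ by \eqref{big}.

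It remains to treat $r\ge2$ pieces, all of minimum degree at least two. If $\sigma\to0$, then $\|Y\|_q=O(s_*^2)=o(\sigma)$. So suppose that $\sigma$ has a positive limit. We must show that $\|Y-\ex Y\|_q=o(1)$. If $b\ge2$, then $u$ improves \eqref{Ybound} by a factor $1/n$. If some $F_i$ meets another piece in $H$, then $N(F_i)$ can be omitted from the bound on $M$. This replaces $s(F_i)$ by $O(n^{-\eps/2})$, by \eqref{sub}. In all other cases $\Gamma$ is connected, and $Y$ is a bounded multiple of $I(\Gamma)/\prod_i(n^{v(F_i)}p^{-|F_i|})^{1/2}$. As $r\ge2$, Lemma~\ref{glue} shows that only disjoint copies of $\Gamma$ contribute to the moments of $Y$, up to $o(1)$. Lemma~\ref{edge} then gives $\ex Y^l=(\ex Y)^l+o(1)$ for every fixed $l$, with $\ex Y=O(1)$. Hence $\|Y-\ex Y\|_q=o(1)$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cluster}]
The argument is of the kind used for cumulants of random permutations in~\cite{Fer}. Fix a tuple of $r$ pieces. For $A\subseteq[r]$, let $m_A$ be the total number of vertices of the pieces indexed by $A$. Define $x_T$ by
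\[
\frac{n^{m_A}}{(n)_{m_A}}=\prod_{\emptyset\ne T\subseteq A}(1+x_T)\qquad\text{for all }A\subseteq[r].
\]
Then $\log(1+x_T)$ is a $|T|$-fold finite difference of
\[
\log\frac{n^m}{(n)_m}=\sum_{j\ge1}\frac1{jn^j}\sum_{i<m}i^j.
\]
The $j$th term is a polynomial in $m$ of degree $j+1$, so $x_T=O(n^{1-|T|})$. Now reset $x_T=-1$ when $T$ is a conflicting pair. Then $\prod_T(1+x_T)/r!$ is the coefficient of the tuple in $f(t)$, and $x_T$ depends only on the pieces in $T$. By the exponential formula, the coefficient of the tuple in $\log f(t)$ is
\[
u=\frac1{r!}\prod_i(1+x_{\{i\}})\sum_{\mathcal T}\prod_{T\in\mathcal T}x_T,
\]
where $\mathcal T$ runs over the connected hypergraphs on $[r]$ whose edges have size at least two. A set $T$ that is not a conflicting pair joins at most $|T|$ components of the conflict graph and has $x_T=O(n^{1-|T|})$. So each product is $O(n^{1-b})$.
\end{proof}

\section{A zero-free region}\label{sec:zero}

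We now show that boundedly many Taylor coefficients determine the moments of $L$ that we need. For a fixed graph $J$, the variable $f_J(1)$ is the number of embeddings of $J$ in $G$ divided by $(n)_{v(J)}p^{|J|}$.

\begin{lemma}\label{transfer}
Fix $B$ and a graph $J$. For every sufficiently large fixed $K$,
\begin{align}
\log\ex L^2&=\sum_{a,b\ge1,\ a+b\le K}[t^as^b]\log\ex\big(f(t)f(s)\big)+O(n^{-B}),\label{T1}\\
\ex\big(Lf_J(1)\big)&=\sum_{k=0}^K[t^k]\frac{\ex(f(t)f_J(1))}{\ex f(t)}+O(n^{-B}).\label{T2}
\end{align}
\end{lemma}

Let $H'$ be either $H$ or $J$, regarded as a graph on a second copy of $[n]$. Let $\pi$ be a uniformly random bijection from $V(H')$ to $V(H)$. For a fixed $K'$ define
\[
\Phi(t,s)=\ex_\pi\sum_{F\subseteq H,\ F'\subseteq\pi H'}t^{|F|}(1-t)^{|H|-|F|}s^{|F'|}(1-s)^{|H'|-|F'|}\,p^{-|F\cap F'|}\prod_{\substack{S\subseteq F\cup F'\\1\le|S|\le K'}}(1+\psi_S),
\]
where $F$ and $F'$ are edge sets. Since $1+tW_e=(1-t)+t1_{\{e\in G\}}/p$, the same expression without the restriction $|S|\le K'$ equals $\ex(f(t)f_{H'}(s))$. This has two consequences.
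\begin{enumerate}
\item[(i)] $\Phi(t,s)$ and $\ex(f(t)f_{H'}(s))$ have the same coefficient of $t^as^b$ whenever $a+b\le K'$.
\item[(ii)] For $t,s\in[0,1]$ all terms are nonnegative. So by Theorem~\ref{prob}, the two functions agree there up to a factor $\exp(O(nd^{-K'/2}))$.
\end{enumerate}
We make no comparison between them at other points.

\begin{lemma}\label{zero}
Let $R=n^{\eps/5}$. Uniformly for complex $t,s$ with $|t|,|s|\le R$, we have $|\Phi(t,s)|=e^{o(n)}$. In particular $\Phi(t,s)\ne0$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{transfer}]
Take $H'=H$ and $K'=K$. By Lemma~\ref{zero}, $\Phi$ has an analytic logarithm on the polydisc. It vanishes at the origin, is real on $[0,1]^2$, and has real part at most $n$. The Borel--Carath\'eodory inequality, applied on complex lines through the origin, gives $|\log\Phi|\le2n$ for $|t|,|s|\le R/2$. By Cauchy's estimate, the terms of degree more than $K$ contribute $O(nR^{-K})$ at each of $(1,1)$, $(1,0)$ and $(0,1)$. By (ii),
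\[
\log\ex L^2=\log\Phi(1,1)-\log\Phi(1,0)-\log\Phi(0,1)+O(nd^{-K/2}).
\]
Together with (i), this gives \eqref{T1}.

Next take $H'=J$ and $K'=K+|J|$. For $|t|\le R$, the function $\Phi(t,s)/\Phi(t,0)$ is a polynomial in $s$ of degree at most $|J|$. It equals $1$ at $s=0$ and has no zeros in the unit disc. So $\Phi(t,1)/\Phi(t,0)$ is analytic in $t$ and has modulus at most $2^{|J|}$. Its value at $t=1$ is within $O(R^{-K})$ of the sum of its Taylor coefficients of order at most $K$. Now (i) and (ii) give \eqref{T2}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{zero}]
In the definition of $\Phi$, expand
\[
p^{-|F\cap F'|}=\sum_{O\subseteq F\cap F'}(1/p-1)^{|O|},\qquad
\prod_S(1+\psi_S)=\sum_{\SS}\prod_{S\in\SS}\psi_S .
\]
For given $\pi$, $O$ and $\SS$, the sum over $F$ and $F'$ factorises over pairs. An edge of $O$ gives a factor $ts$. Any other edge of $\bigcup\SS$ gives $t$, $s$ or $t+s-ts$, according as it lies in $H$ only, in $\pi H'$ only, or in both. All remaining pairs give $1$.

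Split $(O,\SS)$ into the connected components of the hypergraph whose edges are the edges of $O$ and the sets $V(S)$ for $S\in\SS$. A \emph{polymer} $\gamma$ is such a component together with the restriction $\pi_\gamma$ of $\pi$ to the preimage of its vertex set. If it has $m(\gamma)$ vertices, then it occupies $2m(\gamma)$ \emph{points} of $V(H)\sqcup V(H')$. Its weight $z_\gamma$ is $n^{-m(\gamma)}$ times the product of all the factors above that belong to it. A partial bijection of size $m$ extends to $\pi$ with probability $1/(n)_m$. Therefore
\begin{equation}\label{poly}
\Phi(t,s)=\sum_{m=0}^nA_m\frac{n^m}{(n)_m},
\end{equation}
where $A_m$ is the sum of $\prod z_\gamma$ over sets of pairwise disjoint polymers with $\sum m(\gamma)=m$.

\begin{claim}\label{KP}
There is $\eta=o(1)$ such that $\sum_{\gamma\ni x}|z_\gamma|40^{m(\gamma)}\le\eta$ for every point $x$ and all $|t|,|s|\le R$.
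\end{claim}

We assume the claim for now. For $|y|\ge1/10$ put $\Xi(y)=\sum_mA_my^{-m}$. For a set $A$ of points, let $\Xi_A$ be the same sum restricted to polymers inside $A$. For $x\in A$,
\[
\Xi_A=\Xi_{A-x}+\sum_{x\in\gamma\subseteq A}z_\gamma y^{-m(\gamma)}\Xi_{A\setminus\gamma}.
\]
Induction on $|A|$ shows that $\Xi_A\neq0$ and $|\Xi_A/\Xi_{A-x}-1|\le\eta$. Indeed, the induction hypothesis gives $|\Xi_{A\setminus\gamma}/\Xi_{A-x}|\le4^{m(\gamma)}$, and then the claim applies. Multiplying $2n$ such ratios, we get $\Xi(y)=e^{nh(y)}$, where $h$ is analytic on $|y|>1/10$ and $|h|\le4\eta$. The claim also gives $\sum_m|A_m|10^m\le e^{\eta n}$.

By \eqref{poly} and Euler's integral for $(n-m)!$,
\[
\Phi(t,s)=\frac{n^{n+1}}{n!}\int_0^\infty y^ne^{-ny}\,\Xi(y)\,dy,\qquad\text{where}\quad\frac{n^{n+1}}{n!}=e^{n+o(n)}.
\]
For $0<y\le1/10$ we have $|y^n\Xi(y)|\le10^{-n}e^{\eta n}$, so this range contributes $e^{-\Omega(n)}$ to $\Phi$. For larger $y$ the integrand is $e^{-n}e^{n\chi(y)}$, where $\chi(y)=1+\log y-y+h(y)$. Thus the whole range outside $[3/4,5/4]$ contributes $e^{-\Omega(n)}$.

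By Cauchy's estimate, the derivatives of $h$ are $o(1)$ on $|y-1|\le1/2$. So by Rouch\'e's theorem, $\chi'$ has a zero $y_0=1+o(1)$. We have $\chi(y_0)=o(1)$ and $\chi''(y_0)=-1+o(1)$. Move the remaining integral to the segment $y_0+[-1/4,1/4]$. The two short connecting segments contribute $e^{-\Omega(n)}$. On the new segment $\operatorname{Re}\chi''\le-1/2$ and $\chi'''=O(1)$. Laplace's method gives
\[
\int e^{n\chi(y)}\,dy=(1+o(1))\sqrt{2\pi/n}\;e^{n\chi(y_0)} .
\]
This has modulus $e^{o(n)}$, so it dominates all the errors, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Claim~\ref{KP}]
Let $\gamma$ be a polymer with data $(O,\SS,\pi_\gamma)$. A \emph{block} of $\gamma$ is a component of the graph $O$ on the vertex set of $\gamma$, together with the corresponding part of $\pi_\gamma$. Single vertices are allowed as blocks. Give a block with $v$ vertices and $j$ edges the weight $(40/n)^v(R^2/p)^j$. Give $S\in\SS$ the weight $(3R^2)^{|S|}|\psi_S|$. Then $|z_\gamma|40^{m(\gamma)}$ is at most the product of the weights of the blocks and sets of $\gamma$.

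Let $b_v$ be the maximum, over points, of the total weight of the possible $v$-vertex blocks containing that point. Then $b_1=40$. A larger block is specified by a connected subgraph $F$ of one of $H,H'$ containing the point, and an embedding of $F$ in the other graph. There are $O(1)^j$ choices for $F$ with $j$ edges, and $v(F)\le2j$. By \eqref{dens}, there are $O(n^{v(F)}(n^{-\eps}p)^j)$ embeddings. This also holds for embeddings into $J$, since their number is bounded and $F$ embeds in $H$. Hence
\begin{equation}\label{blocks}
\sum_{v\ge2}2^vb_v\le\sum_{j\ge1}O(R^2n^{-\eps})^j=o(1).
\end{equation}

We encode a polymer containing $x$ by exploring it. First record the block of $x$. Whenever a block is recorded, its vertices join a queue. When a vertex leaves the queue, list the sets $S\in\SS$ that contain it and have not been listed yet. Describe each such $S$ by naming its other vertices one at a time, in one of three ways:
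\begin{itemize}
\item as an $H$-neighbour of a vertex of $S$ already named;
\item through its preimage, as an $H'$-neighbour of the preimage of a vertex of $S$ already named;
\item as an arbitrary vertex, which we do exactly $c(S)-1$ times.
\end{itemize}
If a named point is not in a recorded block, record its block at once. Finally, specify which pairs of named vertices form $S$. Since $\gamma$ is connected, the exploration finds all of $\gamma$.

Apart from the choices of new blocks, there are $O(n^{c-1})$ descriptions of sets with $c$ components from a given vertex. By Theorem~\ref{prob}, the total weight of all descriptions is therefore at most
\[
\delta:=\sum_{j=1}^{K'}O(R^2d^{-1/2})^j=o(1).
\]

The record has the shape of a plane tree. The children of a block are its vertices, and the children of a vertex are the sets listed at it. The children of a set are the blocks recorded while describing it, of which there are at most $2K'$. Fix a shape and sum over the choices in the order of the exploration. This bounds the total weight of the polymers of that shape by a product, with a factor $b_v$ for each $v$-vertex block and a factor $\delta$ for each set.

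Let $y_j$ be the sum of these products over the shapes that hang from a vertex and have at most $j$ generations of sets. Then $y_0=1$ and
\[
y_{j+1}\le\sum_{l\ge0}\bigg(\delta\Big(1+\sum_vb_vy_j^v\Big)^{2K'}\bigg)^l .
\]
If $y_j\le2$, then $\sum_vb_vy_j^v\le81$ by \eqref{blocks}, and so $y_{j+1}\le1+O(\delta)$. By induction, $y_j\le1+O(\delta)$ uniformly in $j$. A one-vertex block with no sets is not a polymer. So the sum in the claim is at most $40\cdot O(\delta)+\sum_{v\ge2}2^vb_v=o(1)$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{sec:final}

Put $\xi=X/\sigma$, and let $\zeta$ be a standard normal variable. Every $F\in\C$ with $a_F\neq0$ is admissible. So by Lemma~\ref{clt}, $\xi$ converges to $\zeta$ in distribution and in all moments.

Let $\sigma_k^2=\sum_{F\in\C,\,|F|=k}a_F^2\nu_F^2$, and let $U_k\sim\N(0,\sigma_k^2)$ be independent. Write $\bar\Lambda_k=\Lambda_k-\ex\Lambda_k$. By Lemmas~\ref{clt} and~\ref{coef}, each fixed joint moment of $\xi$ and the variables $\bar\Lambda_k/\sigma$ is within $o(1)$ of the corresponding moment of $\sum_kU_k/\sigma$ and the variables $U_k/\sigma$. We call this the \emph{Gaussian comparison}.

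Put $\bar\Lambda(t)=\sum_k\bar\Lambda_kt^k$. As a formal power series, $f(t)$ is $e^{\bar\Lambda(t)}$ times a deterministic series. Hence the sum in \eqref{T1} equals
\[
\sum_{i,j\ge1}\frac1{i!\,j!}\sum_{k_1+\dots+k_{i+j}\le K}\kappa\big(\bar\Lambda_{k_1},\dots,\bar\Lambda_{k_{i+j}}\big),
\]
where $\kappa$ is the joint cumulant. Take $B=7$ and $K\ge20/\eps$ large enough for \eqref{T1}. By the Gaussian comparison, the terms with $i=j=1$ sum to $(1+o(1))\sigma^2$. Each other term is $o(\sigma^{i+j})=o(\sigma^2)$. Therefore
\begin{equation}\label{second}
\log\ex L^2=(1+o(1))\sigma^2,
\end{equation}
which gives the asserted variance.

Next fix a polynomial $P$. The variable $P(\xi)$ is a polynomial of bounded degree in the edge indicators, and it is invariant under relabelling. So it is a linear combination of boundedly many variables $f_J(1)$. As $\sigma\gg n^{-3}$, the coefficients are bounded by a fixed power of $n$. Applying \eqref{T2} with $B$ and then $K$ large gives
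\[
\ex\big(LP(\xi)\big)-\ex P(\xi)=\sum_{k=1}^K[t^k]\frac{\ex\big(e^{\bar\Lambda(t)}P(\xi)\big)}{\ex e^{\bar\Lambda(t)}}+o(\sigma).
\]
Each summand is a fixed polynomial in joint moments of $\xi$ and the $\bar\Lambda_j/\sigma$, and each of its monomials carries a positive power of $\sigma$. So the Gaussian comparison changes it by $o(\sigma)$. For Gaussian variables the quotient equals $\ex P(\zeta+\sigma^{-1}\sum_j\sigma_j^2t^j)$. This is a polynomial in $t$, of degree at most $K$ when $K$ is large. Consequently
\begin{equation}\label{shift}
\ex\big(LP(\xi)\big)-\ex P(\xi)=\ex P(\zeta+\sigma)-\ex P(\zeta)+o(\sigma).
\end{equation}

Suppose first that $\sigma\to0$. By \eqref{second}, $\ex(L-1)^2\sim\sigma^2$. By \eqref{shift} with $P(x)=x$, we have $\ex((L-1)\xi)\sim\sigma$. Since $\ex\xi^2\to1$,
\[
\ex(L-1-\sigma\xi)^2=o(\sigma^2).
\]
Thus $L=1+X+o_p(\sigma)$ and $\log L=X-\sigma^2/2+o_p(\sigma)$. Part (a) follows.

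Suppose now that $\sigma\to\sigma_0>0$, and put $E(x)=\exp(\sigma_0x-\sigma_0^2/2)$. By \eqref{second} and \eqref{shift}, for every polynomial $P$,
\[
\ex(L-P(\xi))^2\to e^{\sigma_0^2}-2\,\ex P(\zeta+\sigma_0)+\ex P(\zeta)^2=\ex\big(E(\zeta)-P(\zeta)\big)^2 .
\]
Also $E(\xi)-P(\xi)$ converges in distribution to $E(\zeta)-P(\zeta)$. Polynomials are dense in the Gaussian $L^2$ space, so $L-E(\xi)\to0$ in probability. As $\xi$ is tight, $\log L=X-\sigma^2/2+o_p(1)$. This proves part (b) and completes the proof. \qed

\end{document}
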